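\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{template}{Expected Statement}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newenvironment{parts}{\begin{list}{}{\setlength{\itemindent}{0pt}
  \setlength{\labelwidth}{1.5\parindent}\setlength{\labelsep}{.5\parindent}
  \setlength{\leftmargin}{2\parindent}\setlength{\itemsep}{0pt}}}{\end{list}}
\newcommand{\Part}[1]{\item[\upshape#1]}

\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\z}{\zeta}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Ksep}{K^{\textup{sep}}}
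\newcommand{\hhat}{{\hat h}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Ih's Conjecture for Drinfeld Modules]
{Ih's Conjecture for Drinfeld Modules in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Ih's conjecture for powers of a Drinfeld
module of generic characteristic, in every rank and every dimension:
the torsion points that are $S$-integral with respect to a
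hypersurface can be Zariski dense only if the hypersurface is a union
of torsion cosets. We also improve the Liouville bound for the
distance from a torsion point to a hypersurface by a power of the
degree of the point. Both results come from a separation inequality
that is linear in the degree of the approximating number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we ask how close a torsion point can come to a fixed
hypersurface, and what the answer implies about integrality. Let $G$
be a torus, an abelian variety, or a power of a Drinfeld module over a
global field $K$, and let $V\subset G$ be a hypersurface. Two
statements are expected to hold.

\begin{template}[Integrality]
Unless every component of $V$ is a torsion coset, the torsion points
of $G(\Kbar)$ that are $S$-integral with respect to $V$ are not
Zariski dense.
\end{template}

\begin{template}[Proximity]
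At each place of $K$, the torsion points $\xi\notin V$ satisfy
\[
-\log\dist(\xi,V)\le o\bigl([K(\xi):K]\bigr).
\]
\end{template}

The first statement is Ih's conjecture; see \cite[\S3]{BIR}. For
$G=\GG_m^d$, the second is a weak form of Myerson's problem on small
sums of roots of unity \cite{Mye}. Liouville's inequality gives it
with $O$ in place of $o$. That just fails to suffice for Ih's
conjecture, since it allows a single conjugate of $\xi$ to cancel the
contributions of all the others to the product formula.

Over number fields, Baker, Ih and Rumely \cite{BIR} proved Ih's
conjecture for $\GG_m$ and for elliptic curves. In higher dimension it
is open. Dimitrov and Habegger \cite{DH} proved it in $\GG_m^d$ for
essentially atoral hypersurfaces, which meet the closure of the
torsion points in a small set. Habegger \cite{Hab} bounded sums of
roots of unity of prime order outside a sparse set of primes. Cheng
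\cite{Che} proved the proximity statement for such sums assuming the
$abc$ conjecture uniformly over fields of unbounded degree, and he
records it as open already for five terms.

Over function fields, de Jong, Looper and Shokrieh \cite{dJLS}
recently proved Ih's conjecture for torsion points of order prime to
the characteristic on abelian varieties. Drinfeld modules are closer
to the number field situation, because their torsion points accumulate
at the infinite places. Ghioca and Tucker \cite{GT} and Ghioca
\cite{Ghi} treated Ih's conjecture for Drinfeld modules in dimension
one. To our knowledge it has remained open in every dimension
$d\ge2$, even for the Carlitz module. We prove it in all cases.

In the next two theorems, $K$ is a global function field, $\f$ is a
Drinfeld module of generic characteristic over $K$ acting diagonally
on $\GG_a^d$, and $P\in K[x_1,\dots,x_d]$ is non-constant. A
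\emph{torsion coset} is a translate, by a torsion point, of a
connected algebraic subgroup of $\GG_a^d$ that is stable under $\f$.

\begin{theorem}[Ih's conjecture for Drinfeld modules]\label{thm:ih}
Let $S$ be a finite set of places of $K$. Suppose that the torsion
points $\xi\in\Kbar{}^d$ for which $P(\xi)$ is an $S$-unit are Zariski
dense in $\GG_a^d$. Then every irreducible component of the
hypersurface $P=0$ is a torsion coset.
\end{theorem}

\begin{theorem}[Proximity]\label{thm:prox}
Let $v$ be a place of $K$ and let $\e>0$. There is a constant $C$ such
that for all torsion points $\xi\in\Kbar{}^d$ with $P(\xi)\ne0$ and
all extensions $w$ of $v$ to $\Kbar$,
\[
-\log\bigl|P(\xi)\bigr|_w\le C\,[K(\xi):K]^{1-1/d^2+\e}.
\]
\end{theorem}

\begin{example}
For the Carlitz module $\f_T(x)=Tx+x^q$, the closure of the torsion at
infinity is a compact open subgroup of a line over $\FF_q((1/T))$. So
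torsion points accumulate along an infinite compact subset of the
curve $x_1=Tx_2$, although this curve is not a torsion coset. This is
the analogue of the case that is excluded in \cite{DH}.
\end{example}

\begin{remark}
We prove nothing about number fields. Our argument differentiates the
elements of $\Ksep$, and Ih's original conjecture remains open.
\end{remark}

The steps of the proof, and the earlier ideas that they use, are as
follows.
\begin{parts}
\Part{\textbullet}
Place many conjugates of $\xi$ on one translate of a one-parameter
subgroup of small degree. For roots of unity this compression of
exponents is used in \cite{DH} and \cite{Che}. See
Section~\ref{sec:lines}.
\Part{\textbullet}
Bound the Taylor coefficients of the points where this line meets
$P=0$, by an inverse function theorem that is uniform over all
places. See Section~\ref{sec:ift}.
\Part{\textbullet}
Prove that those points stay away from the torsion. This replaces both
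linear forms in logarithms and the uniform $abc$ conjecture. It is a
Wronskian argument in the tradition of \cite{BM,SV}, applied to the
$N$-torsion viewed as a vector space of dimension $O(\log|N|)$. See
Section~\ref{sec:sep}.
\Part{\textbullet}
Combine this with a distribution relation to prove
Theorem~\ref{thm:prox}, and to show that integrality forces the
intersection points to have small total height. Distribution,
separation and a quantitative inverse function theorem are used
together in \cite{MS}, for a fixed morphism. Our morphisms vary, so we
prove the versions that we need. See Section~\ref{sec:dist}.
\Part{\textbullet}
Prove a Bogomolov theorem for hypersurfaces, count the intersection
points, and deduce Theorem~\ref{thm:ih}. See
Sections~\ref{sec:bog}, \ref{sec:count} and~\ref{sec:proof}.
\end{parts}

\section{Notation and Terminology}

For standard facts about Drinfeld modules we refer to
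\cite[Ch.~4]{Gos}. We use the following notation.

\begin{parts}
\Part{\textbullet}
$F$ is a global function field of characteristic $p$ with constant
field $\FF_q$, and $A\subset F$ is the ring of functions regular away
from a place $\infty$. We put $|a|=\#(A/aA)$, extend this absolute
value to $F_\infty$, and write $|\gn|=\#(A/\gn)$ for ideals. Vectors
have the maximum norm. We fix a non-constant $T\in A$.
\Part{\textbullet}
$K/F$ is finite, and $\f$ is a Drinfeld $A$-module of rank $r$ over
$K$, so $\f_a(x)=ax+\dots+\Delta_ax^{|a|^r}$. For $b\in A^d$ we write
$\f_b(x)=\bigl(\f_{b_1}(x),\dots,\f_{b_d}(x)\bigr)$. Likewise a
$d\times d$ matrix $g$ over $A$ gives an endomorphism $\f_g$ of
$\GG_a^d$, which is finite and surjective if $\det g\ne0$.
\Part{\textbullet}
The absolute values $v\in M_K$ are normalized so that the product
formula holds, and $M(\Kbar)$ is the set of their extensions to
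$\Kbar$. If a function $\la$ on $M(\Kbar)$ factors through the places
of a finite extension $L/K$ and has finite support there, we put
\[
\int\la=\sum_{w\in M_L}\frac{[L_w:K_v]}{[L:K]}\,\la(w),
\]
and $\int_S\la$ is the sum over the places above $S$. A \emph{weight}
is such a function with $\la\ge0$. An \emph{$M_K$-constant} is a weight
with $L=K$.
\Part{\textbullet}
We enlarge $S$ so that it contains the places above $\infty$, and so
that outside $S$ the coefficients of $P$ and of all $\f_a$ are
integral and $\Delta_T$ is a unit.
\Part{\textbullet}
The letter $C$ denotes positive constants and $c$ denotes
$M_K$-constants. They may change from line to line. They depend on
$K,\f,P,S$ and on the auxiliary choices made in this section, but not
on any torsion point.
\end{parts}

\subsection{Canonical heights}
The local and global canonical heights \cite{Den} are
\[
G_w(x)=\lim_{k\to\infty}|T|^{-rk}\log^+\bigl|\f_{T^k}(x)\bigr|_w,
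\qquad \hhat(x)=\int G_w(x).
\]
They satisfy
\[
G_w\circ\f_a=|a|^rG_w,\qquad
\bigl|G_w(x)-\log^+|x|_w\bigr|\le c(w),
\]
and $G_w(x+y)\le\max\{G_w(x),G_w(y)\}$. We have $\hhat(x)=0$ if and
only if $x$ is torsion. For $y\in\Kbar{}^d$ we put
$\hhat(y)=\sum\hhat(y_i)$.

Let $\kappa_w=(|T|^r-1)^{-1}\log|\Delta_T|_w$, so $\int\kappa_w=0$.
Comparing leading coefficients in $\f_a\f_T=\f_T\f_a$ gives
\begin{equation}\label{eq:kappa}
\log|\Delta_a|_w=\bigl(|a|^r-1\bigr)\kappa_w .
\end{equation}
Outside $S$ we have $G_w=\log^+|\cdot|_w$ and $\kappa_w=0$.

\subsection{Taylor series}
Fix $t\in K$ with $K/\FF_q(t)$ separable. By Hensel's lemma there is a
unique $\FF_q$-algebra homomorphism
\[
\Dcal\colon\Ksep\longrightarrow\Ksep[[X]],\qquad
\Dcal y=\sum_{k\ge0}(\partial_ky)X^k,
\]
with $\partial_0y=y$ and $\Dcal t=t+X$. We apply $\Dcal$ to polynomials
coefficient by coefficient.

\begin{definition}
A weight $\la$ is a \emph{majorant} of $y\in\Ksep$ if
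\[
|\partial_ky|_w\le e^{(k+1)\la(w)}
\quad\text{for all $k\ge0$ and all $w\in M(\Kbar)$.}
\]
\end{definition}

The sum of majorants of $y$ and $y'$ is a majorant of $yy'$. Every
element of $K$ has an $M_K$-constant as a majorant. This is
Eisenstein's theorem, and it also follows from
Proposition~\ref{prop:ift} applied to a minimal polynomial over
$\FF_q[t]$.

\subsection{Two quoted theorems and a reduction}\label{sec:red}

\begin{theorem}[Pink--R\"utsche \cite{PR}]\label{thm:PR}
If $\End_{\Kbar}(\f)=A$, then the Galois action on the torsion module
$(F/A)^r$ of $\f$ has open image in $\GL_r(\hat A)$.
\end{theorem}

\begin{theorem}[Scanlon \cite{Sca}]\label{thm:MM}
An irreducible subvariety of $\GG_a^d$ in which the torsion points are
Zariski dense is a torsion coset.
\end{theorem}

So for Theorem~\ref{thm:ih} it is enough to prove that the torsion
points are dense in the hypersurface $P=0$. This assertion and
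Theorem~\ref{thm:prox} are unaffected by enlarging $K$. They may also
be proved after replacing $P$ by $P\circ\iota$ for an isogeny
$\iota\colon\f'\to\f$, because $\iota$ maps the torsion of $\f'$ onto
that of $\f$ with bounded fibers. Now $\f$ is isogenous to a Drinfeld
module whose endomorphism ring is a maximal order $A'$
\cite[\S4.7]{Gos}, and this is a Drinfeld $A'$-module with the same
torsion points. \emph{We therefore assume from now on that
$\End_{\Kbar}(\f)=A$}, and we fix a non-zero ideal $\gm$ such that the
Galois image contains every $g\in\GL_r(\hat A)$ with
$g\equiv1\bmod\gm$.

\section{Galois conjugates on a line}\label{sec:lines}

For a torsion point $\xi\in\Kbar{}^d$, we write $\gn$ for its
annihilator and put $n=\log|\gn|$. Only finitely many $\xi$ have
bounded $n$, so we always assume that $n$ is large.

\begin{proposition}\label{prop:line}
There are non-zero $N\in\gn$ and $b\in A^d$, and a subset
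$\Omega\subset\f[N]$, with the following properties.
\begin{parts}
\Part{(a)} $e^n\le|N|\le Ce^n$ and
$|b|\le|N|\exp\bigl(-n/d+Cn/\sqrt{\log n}\,\bigr)$.
\Part{(b)} $\#\bigl(\f[N]\smallsetminus\Omega\bigr)\le C|N|^r/\sqrt{\log n}$.
\Part{(c)} $\xi+\f_b(\z)$ is conjugate to $\xi$ over $K$ for all $\z\in\Omega$.
\end{parts}
Moreover,
\begin{equation}\label{eq:degree}
\exp\bigl(rn-Cn/\sqrt{\log n}\,\bigr)\le[K(\xi):K]\le e^{rdn}.
\end{equation}
\end{proposition}

\begin{proof}
View $\xi$ as an $r\times d$ matrix over $F/A$, on which Galois acts
from the left. Its rows generate a module $M\subset(F/A)^d$ with
annihilator $\gn$, so $M$ contains a copy of $A/\gn$. Let
$Z=n/\sqrt{\log n}$, and let $\gq$ be the product of all primes with
$|\gp|\le Z$. Then $\log|\gq|\le CZ$.

The inverse image of $\gm\gq M$ in $F^d$ is a lattice that contains
$A^d$ with index at least $|\gn|/|\gm\gq|$. By Minkowski's theorem for
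function fields \cite{Mah}, it contains a row vector $x\ne0$ with
\[
|x|\le C\bigl(|\gq|/|\gn|\bigr)^{1/d}.
\]
Choose a non-zero $N\in\gn$ with $|N|\le C|\gn|$ and put $b=Nx\in A^d$.
This gives (a).

We have $x\equiv\mu\xi\pmod{A^d}$ for a row vector $\mu$ with entries
in $\gm\gq$. Write $\z\in\f[N]$ as $u/N$ with a column vector
$u\in A^r$. Then
\[
\xi+\f_b(\z)=\xi+ux=(1+u\mu)\xi,\qquad\det(1+u\mu)=1+\mu u.
\]
Let $\Omega$ be the set of $\z$ such that $1+\mu u\notin\gp$ for all
$\gp\mid\gn$. For $\z\in\Omega$, the adelic matrix that equals $1+u\mu$
at the primes dividing $\gn$ and $1$ elsewhere is invertible and is
congruent to $1$ modulo $\gm$. This gives (c).

The condition at $\gp$ always holds if $|\gp|\le Z$. Otherwise it fails
for a proportion at most $1/Z$ of the points $\z$. At most $n/\log Z$
primes with $|\gp|>Z$ divide $\gn$, and (b) follows.

The upper bound in \eqref{eq:degree} is the order of $\f[\gn]^d$. For
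the lower bound, take an $A$-linear combination of the coordinates of
$\xi$ whose annihilator is $\gn$, and apply (a), (b), (c) to it with
$d=1$. The fibers of $\f_b$ have $|b|^r$ points, so we obtain at least
$\#\Omega/|b|^r$ conjugates.
\end{proof}

\section{An inverse function theorem for Taylor series}\label{sec:ift}

For simple roots, the next result is a formal version of Newton's
method; compare \cite[\S7]{MS}. We also need to allow multiple and
inseparable roots.

\begin{proposition}[Inverse function theorem]\label{prop:ift}
Let $f\in\Ksep[x]$ have a root $\g\in\Kbar$ of multiplicity $m=p^sm'$,
where $p\nmid m'$. Write
\[
(\Dcal f)(\g+u)=\sum_{k,j}f_{kj}X^ku^j,
\]
and suppose that $\la$ is a weight with
$|f_{kj}|_w\le e^{(k+j+1)\la(w)}$ for all $k,j,w$. Then $z=\g^{p^s}$
lies in $\Ksep$ and has the majorant
\[
(m+2)^2\bigl(\la+\log^+|f_{0m}^{-1}|_w\bigr)+m\log^+|\g|_w .
\]
\end{proposition}

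\begin{proof}
The minimal polynomial of $\g$ over $\Ksep$ is a power of $x-\g$ whose
degree is a power of $p$ dividing $m$. Hence $z\in\Ksep$, and
\begin{equation}\label{eq:factor}
f=(x^{p^s}-z)^{m'}f_1\quad\text{with $f_1\in\Ksep[x]$ and $f_1(\g)\ne0$.}
\end{equation}

Fix $w$. We work in a valued extension of $\Kbar$, with valuation ring
$\Ocal$, that contains an element $\alpha$ with $|\alpha|=e^{\la(w)}$.
Put $\theta=f_{0m}\alpha^{-m-1}\in\Ocal$, and substitute
\[
X=\theta^{m+1}Y/\alpha,\qquad u=\theta U/\alpha .
\]
Then $\alpha^{-1}\theta^{-m-1}(\Dcal f)(\g+u)$ lies in $\Ocal[[Y]][U]$,
and modulo $Y$ it has the form $U^m\bigl(1+Uh(U)\bigr)$ with
$h\in\Ocal[U]$. These two factors generate the unit ideal of
$\Ocal[U]$. By Hensel's lemma, there is a monic factor in
$\Ocal[[Y]][U]$ that is congruent to $U^m$ modulo $Y$.

Such a factor is unique even over the fraction field of $\Ocal$.
Applying $\Dcal$ to \eqref{eq:factor} therefore identifies it as
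\[
\Bigl(U^{p^s}-(\alpha/\theta)^{p^s}(\Dcal z-z)\Bigr)^{m'}.
\]
Its coefficient of $U^{m-p^s}$ shows that
$(\alpha/\theta)^{p^s}(\Dcal z-z)\in\Ocal[[Y]]$. Thus
$|\partial_kz|_w\le|\alpha\theta^{-m-1}|^k$ for $k\ge1$, which gives the
stated majorant.
\end{proof}

To apply this we need two lemmas. For a weight $\la$, we write
\[
\Bigl\|\sum f_{kj}X^ku^j\Bigr\|_{w,\la}=\sup_{k,j}|f_{kj}|_w\,e^{-(k+j)\la(w)}.
\]

\begin{lemma}\label{lem:lip}
Let $a\in A$ and $1\le B\le e^{2n}$ with $|a|\le B$, and let
$\g\in\Kbar$. For suitable $C$ and $c$, the weight
$\la=C\bigl(nc+B^rG_w(\g)\bigr)$ satisfies
\[
\bigl\|(\Dcal\f_a)(\g+u)-\f_a(\g)\bigr\|_{w,\la}\le1
\quad\text{and}\quad
\log^+\bigl|\f_a(\g)\bigr|_w\le\la(w).
\]
\end{lemma}

\begin{proof}
The second bound is clear. Fix a basis $\{a_i\}$ of $A$ over
$\FF_q[T]$. Then $a$ is an $\FF_q$-linear combination of elements
$a_iT^j$ with $|T^j|\le CB$, and hence with $j\le Cn$. Let $c$ be a
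majorant of all coefficients of $\f_T$ and of the $\f_{a_i}$, and
assume that $\la\ge c$. Each such coefficient $y$ satisfies
\[
\|\Dcal y\|_{w,\la}\le e^{c}\quad\text{and}\quad
\|\Dcal y-y\|_{w,\la}\le e^{2c-\la}.
\]

Put $\g_j=\f_{T^j}(\g)$ and $\e_j=(\Dcal\f_{T^j})(\g+u)-\g_j$. We have
$\e_0=u$ and $\log^+|\g_j|_w\le CB^rG_w(\g)+c$. By additivity,
\[
\e_{j+1}=(\Dcal\f_T)(\e_j)+(\Dcal\f_T-\f_T)(\g_j).
\]
So as long as $\|\e_j\|_{w,\la}\le1$, induction gives
\[
\log\|\e_{j+1}\|_{w,\la}\le(j+1)c+C\bigl(c+B^rG_w(\g)\bigr)-\la .
\]
One more step of the same kind applies $\f_{a_i}$. All of these bounds
are at most $0$ if the constant in the definition of $\la$ is large.
\end{proof}

\begin{lemma}\label{lem:mult}
There is an integer $m_0$ such that for all $y\in\Kbar{}^d$ and
$b\in A^d$, the polynomial $P\bigl(y+\f_b(x)\bigr)$ either is zero or
has only roots of multiplicity at most $m_0$.
\end{lemma}

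\begin{proof}
After changing $y$, we may assume that the root is $x=0$. Let
$\exp_\f(u)=u+\cdots\in K[[u]]$ be the exponential of $\f$, so
$\f_a(\exp_\f u)=\exp_\f(au)$. For indeterminates $y_i$ and $\beta_i$,
write
\[
P\bigl(y_1+\exp_\f(\beta_1u),\dots,y_d+\exp_\f(\beta_du)\bigr)
=\sum_{k\ge0}P_k(y,\beta)u^k .
\]
The ideal of $K[y,\beta]$ generated by all of the $P_k$ is generated by
$P_0,\dots,P_{m_0}$ for some $m_0$. Now specialize $\beta$ to $b$.
\end{proof}

\begin{corollary}\label{cor:size}
Let $\xi,N,b$ be as in Proposition~\textup{\ref{prop:line}}.
\begin{parts}
\Part{(a)} The points of $\f[N]$ have a common majorant $\la_N$ with
$\int\la_N\le Cn$.
\Part{(b)} There is a number $\rho=e^{-Cn}$ such that for all $w$ above
$S$, the non-zero points of $\f[N]$ satisfy $|\z|_w>\rho$, and the maps
$\f_N$ and $\f_{b_i}$ send the disc $|u|_w\le\rho$ into the unit disc.
\Part{(c)} Suppose that $Q(x)=P\bigl(\xi+\f_b(x)\bigr)$ is non-zero, and
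let $\g$ be a root of $Q$. There is a power $p^s\le m_0$ such that
$\g^{p^s}$ lies in $\Ksep$ and has a majorant $\la$ with
\[
\int\la\le C\bigl(n+|b|^r\hhat(\g)\bigr).
\]
\end{parts}
\end{corollary}

\begin{proof}
(a)\enspace Apply Lemma~\ref{lem:lip} and Proposition~\ref{prop:ift} to
$f=\f_N$. Here $m=1$, $f_{01}=N$ and $G_w(\g)=0$, and
$\int\log^+|N^{-1}|_w\le Cn$.

\noindent(b)\enspace The last assertion is Lemma~\ref{lem:lip} with
$\g=0$ and $X=0$. The same lemma shows that the coefficient of $u^j$ in
$\f_N(u)$ is at most $e^{Cnj}$. So a non-zero root $\z$ with
$e^{Cn}|\z|_w<1$ satisfies $|N\z|_w\le\bigl(e^{Cn}|\z|_w\bigr)^2$.
Since $|N|_w\ge e^{-Cn}$ above $S$, this bounds $|\z|_w$ from below.

\noindent(c)\enspace We have $\xi\in\f[N]^d$ and
\[
(\Dcal Q)(\g+u)=(\Dcal P)\bigl(\Dcal\xi+(\Dcal\f_b)(\g+u)\bigr).
\]
By (a) and Lemma~\ref{lem:lip}, Proposition~\ref{prop:ift} applies to
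$f=Q$ with the weight $\la'=C\bigl(nc+\la_N+|b|^rG_w(\g)\bigr)$. We have
$m\le m_0$ by Lemma~\ref{lem:mult}, and the product formula gives
\[
\int\log^+|f_{0m}^{-1}|_w=\int\log^+|f_{0m}|_w\le(m+1)\int\la'.
\]
Finally, $\int\log^+|\g|_w\le\hhat(\g)+C$.
\end{proof}

\section{The separation inequality}\label{sec:sep}

In this section $N$ is as in Proposition~\ref{prop:line}. We fix
$p^s\le m_0$ and put
\[
H=\bigl\{\z^{p^s}:\z\in\f[N]\bigr\}.
\]
This is an $\FF_q$-vector space of dimension at most $Cn$, and its
elements have the majorant $m_0\la_N$.

\begin{theorem}[Separation inequality]\label{thm:sep}
If $z\in\Ksep\smallsetminus H$ has the majorant $\la$, then
\[
\int_S\log^+\frac1{\dist_w(z,H)}\le Cn^2\Bigl(n+\int\la\Bigr).
\]
\end{theorem}

\begin{remark}
A place of $K(z)$ has mass at least $1/[K(z):K]$, so at a single place
the bound is linear in the degree of $z$. Liouville's inequality
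applied to $\f_N$ would have $|N|^r$ in place of a power of $n$.
\end{remark}

We first show that small numbers have small derivatives, and that few
derivatives are needed to give coordinates on $H$.

\begin{lemma}\label{lem:small}
Let $y_1,\dots,y_l\in\Ksep$ have the majorant $\la$. Then for all
$y\in K[y_1,\dots,y_l]$, all $w$ above $S$, and all $k\ge0$,
\[
|\partial_ky|_w\le|y|_w\,e^{k(\la(w)+c(w))},
\]
where $c$ depends only on $K$, $t$ and $S$.
\end{lemma}

\begin{proof}
Let $w$ lie above $v\in S$, and let $\pi\in K$ be a uniformizer at $v$.
Choose $c(v)>0$ so large that $\|\Dcal\pi-\pi\|_{w,c}<|\pi|_w$. Then
$\Dcal$ extends by continuity to $K_v$, and
$\|\Dcal y\|_{w,\la+c}=|y|_w$ for $y\in K_v$. It extends further to the
finite separable extension $L=K_v[y_1,\dots,y_l]$.

The series $\Dcal y_i$ converge on the closed disc of radius
$e^{-\la(w)-c(w)}$, so the same is true of $\Dcal y$ for all $y\in L$.
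The Gauss norm on this disc is multiplicative. Hence
$y\mapsto\|\Dcal y\|_{w,\la+c}$ is an absolute value on $L$ extending
that of the complete field $K_v$, and so it equals $|\cdot|_w$.
\end{proof}

\begin{lemma}\label{lem:rank}
The $\FF_q$-linear maps
\[
y\longmapsto(\partial_ky)^{q^j}\qquad(0\le k\le Cn,\ \ 0\le j\le C)
\]
span $\operatorname{Hom}_{\FF_q}(H,\Ksep)$ over $\Ksep$.
\end{lemma}

\begin{proof}
Fix a place $w$ above $\infty$. The period lattice of $\f$ at $w$ lies
in a finite extension $k((\pi))$ of the completion of $K$
\cite[\S4.6]{Gos}. This field then contains all torsion points, since
they are the values of $\exp_\f$ on the $F$-span of the lattice.

Torsion points are bounded at $w$. So there is a fixed $k_0$ such that
$\pi^{k_0}y=\sum_{i\ge0}\alpha_i(y)\pi^i$ with $\alpha_i(y)\in k$ for
all $y\in H$. By Corollary~\ref{cor:size}(b), the map
$(\alpha_i)_{i\le Cn}$ is injective on $H$. Every $\FF_q$-linear map
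$k\to k$ is a $k$-linear combination of the maps $x\mapsto x^{q^j}$ with
$j<[k:\FF_q]$. Hence the matrix formed by the values of the
$\alpha_i^{q^j}$ on a basis of $H$ has rank $\dim H$.

Let $\Dcal'y=\sum(\partial'_iy)Y^i$ be the Taylor series with respect to
$\pi$. Then $\partial'_i(\pi^{k_0}y)$ is integral and is congruent to
$\alpha_i(y)$ modulo $\pi$. So the matrix formed from the maps
$y\mapsto\partial'_i(\pi^{k_0}y)^{q^j}$ also has rank $\dim H$.

Finally, $\Dcal'y$ is obtained from $\Dcal y$ by substituting
$X=\Dcal't-t$. Together with the product rule, this expresses
$\partial'_i(\pi^{k_0}y)$ as a $k((\pi))$-linear combination of
$\partial_0y,\dots,\partial_iy$, with coefficients independent of $y$.
Thus the matrix formed from the maps $(\partial_iy)^{q^j}$ has rank
$\dim H$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:sep}$]
Replace $\la$ by $\la+m_0\la_N+c$, with $c$ as in
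Lemma~\ref{lem:small}. Let $\z_1,\dots,\z_h$ be a basis of $H$. Among
the maps in Lemma~\ref{lem:rank}, choose $\Lambda_1,\dots,\Lambda_h$
with $\delta=\det\bigl(\Lambda_i(\z_j)\bigr)\ne0$. By Cramer's rule
there are linear combinations $L_1,\dots,L_h$ of the $\Lambda_i$, whose
coefficients are cofactors, such that
\[
L_i\Bigl(\sum a_j\z_j\Bigr)=\delta a_i\qquad\text{for all $a_j\in\FF_q$.}
\]
Both $\delta$ and the cofactors are bounded at $w$ by
$e^{Cn^2\la(w)}$. Consider the additive maps
\[
E_0(y)=\delta y-\sum_iL_i(y)\z_i,\qquad
E_i(y)=L_i(y)^q-\delta^{q-1}L_i(y)\quad(1\le i\le h).
\]
They vanish on $H$. Conversely, if they all vanish at $y$, then
$L_i(y)/\delta\in\FF_q$ for all $i$, and so $y\in H$. Hence one of them,
say $E$, satisfies $E(z)\ne0$.

At every place we have $|E(z)|_w\le e^{Cn^2\la(w)}$. If $w$ lies above
$S$ and $\z\in H$ satisfies $|z-\z|_w\le1$, then Lemma~\ref{lem:small}
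gives the better bound
\[
\bigl|E(z)\bigr|_w=\bigl|E(z-\z)\bigr|_w\le|z-\z|_w\,e^{Cn^2\la(w)}.
\]
The theorem follows from the product formula for $E(z)$.
\end{proof}

\section{The distribution relation}\label{sec:dist}

Let $\xi$ be a torsion point with $P(\xi)\ne0$, and take $N,b,\Omega$
from Proposition~\ref{prop:line}. We write
\[
Q(x)=P\bigl(\xi+\f_b(x)\bigr)=a_Q\prod_\g(x-\g),
\]
where roots are always repeated according to multiplicity. Then
$\deg Q\le C|b|^r$, and $Q(\z)$ is a conjugate of $P(\xi)$ for each
$\z\in\Omega$. The main result of this section is the following.

\begin{theorem}\label{thm:small}
If $P(\xi)$ is an $S$-unit, then
$\sum_\g\hhat(\g)\le C/\sqrt{\log n}$.
\end{theorem}

With $\rho$ as in Corollary~\ref{cor:size}(b), we define
\begin{align*}
\Mcal_w&=\log|a_Q|_w+\sum_\g\bigl(G_w(\g)-\kappa_w\bigr),\\
Q_w^*(\z)&=\sup_{|u|_w\le\rho}\bigl|Q(\z+u)\bigr|_w
=|a_Q|_w\prod_\g\max\bigl\{|\z-\g|_w,\rho\bigr\}.
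\end{align*}
Outside $S$, the number $\Mcal_w$ is the logarithm of the Gauss norm of
$Q$, so it is at most $0$. The product formula therefore gives
\begin{equation}\label{eq:global}
0\le\sum_\g\hhat(\g)=\int\Mcal_w\le\int_S\Mcal_w .
\end{equation}
Torsion points are bounded above $S$, so Corollary~\ref{cor:size}(b)
gives
\begin{equation}\label{eq:upper}
\log Q_w^*(\z)\le C\qquad\text{for $\z\in\f[N]$ and $w$ above $S$.}
\end{equation}

\begin{lemma}[Distribution relation]\label{lem:dist}
For $w$ above $S$ we have
\[
\sum_{\z\in\f[N]}\log Q_w^*(\z)=|N|^r\Mcal_w+O\bigl(n|b|^r\bigr).
\]
In particular, $\Mcal_w\le C$ above $S$, and $\sum_\g\hhat(\g)\le C$.
\end{lemma}

\begin{proof}
Since $\prod_{\z\in\f[N]}(x-\z)=\f_N(x)/\Delta_N$, we have
\[
\prod_{\z\in\f[N]}\max\bigl\{|\g-\z|_w,\rho\bigr\}
=|\Delta_N|_w^{-1}\max\Bigl\{\bigl|\f_N(\g)\bigr|_w,\,
\sup_{|u|_w\le\rho}\bigl|\f_N(u)\bigr|_w\Bigr\}.
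\]
The supremum lies between $|N|_w\,\rho\ge e^{-Cn}$ and $1$. By
\eqref{eq:kappa}, the logarithm of the right-hand side is thus
$|N|^r\bigl(G_w(\g)-\kappa_w\bigr)+O(n)$. Now sum over $\g$. The last
assertions follow from \eqref{eq:global} and \eqref{eq:upper}, since
$n|b|^r\le|N|^r$.
\end{proof}

\begin{lemma}\label{lem:excess}
For $\z\in\Omega$, put $e_w(\z)=\log Q_w^*(\z)-\log|Q(\z)|_w\ge0$. Then
\[
\int_S\,\sum_{\z\in\Omega}e_w(\z)\le Cn^3|b|^r .
\]
\end{lemma}

\begin{proof}
We have $e_w(\z)=\sum_\g\log^+\bigl(\rho/|\z-\g|_w\bigr)$. By
Corollary~\ref{cor:size}(b), each $\g$ is within $\rho$ of at most one
point of $\f[N]$. If $\g\in\f[N]$, that point is $\g$ itself, which is
not in $\Omega$ because $Q$ does not vanish on $\Omega$. Hence
\[
\sum_{\z\in\Omega}e_w(\z)\le\sum_{\g\notin\f[N]}\log^+\frac1{\dist_w\bigl(\g,\f[N]\bigr)} .
\]
Apply Theorem~\ref{thm:sep} to $z=\g^{p^s}$, using
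Corollary~\ref{cor:size}(c). The term belonging to $\g$ has integral at
most $Cn^2\bigl(n+|b|^r\hhat(\g)\bigr)$. It remains to use
$\deg Q\le C|b|^r$ and $\sum\hhat(\g)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:small}$]
For $\z\in\Omega$, the number $Q(\z)$ is an $S$-unit, so
$\int_S\log|Q(\z)|_w=0$. We integrate Lemma~\ref{lem:dist} over $S$,
using Lemma~\ref{lem:excess} on $\Omega$ and \eqref{eq:upper} on its
complement. This yields
\[
|N|^r\int_S\Mcal_w\le Cn^3|b|^r+C\,\#\bigl(\f[N]\smallsetminus\Omega\bigr).
\]
Now apply \eqref{eq:global} and Proposition~\ref{prop:line}(a,b).
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:prox}$]
We may assume that $v\in S$. Put $D=[K(\xi):K]$. Let $w_0$ be a place
of $K(\xi)$ above $v$, let $l$ be its local degree, and put
$\eta=-\log|P(\xi)|_{w_0}$.

Each $\z\in\Omega$ defines an embedding $K(\xi)\to\Kbar$ by
$\xi\mapsto\xi+\f_b(\z)$. Let $\Wcal_\z\subset M(\Kbar)$ be the set of
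places that pull back to $w_0$ under this embedding. It has mass $l/D$.
A given place pulls back to $w_0$ under at most $l$ embeddings, so it
lies in $\Wcal_\z$ for at most $l|b|^r$ points $\z$.

Since $\z$ is bounded above $S$, every root $\g$ satisfies
\[
\log\max\bigl\{|\z-\g|_w,\rho\bigr\}\ge G_w(\g)-\kappa_w-Cn.
\]
Hence $\log Q_w^*(\z)\ge\Mcal_w-Cn|b|^r$. Fix $C_1$ with
$\Mcal_w\le C_1$ above $S$. For $w\in\Wcal_\z$ we then have
\[
\eta-Cn|b|^r\le(C_1-\Mcal_w)+e_w(\z).
\]
Both terms on the right are non-negative, and
$\int_S(C_1-\Mcal_w)\le C$ by \eqref{eq:global}. Integrating over
$\Wcal_\z$, summing over $\z$, and using Lemma~\ref{lem:excess}, we get
\[
\frac{l\,\#\Omega}{D}\bigl(\eta-Cn|b|^r\bigr)\le Cl|b|^r+Cn^3|b|^r .
\]
By Proposition~\ref{prop:line}, both $\#\Omega$ and $D$ are at least
$|N|^re^{-o(n)}$. Therefore $\eta\le D\,e^{-rn/d+o(n)}$. By
\eqref{eq:degree} we have $e^{-rn/d}\le D^{-1/d^2}$ and
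$n\le C\log D$, which completes the proof.
\end{proof}

\section{Small points on a hypersurface}\label{sec:bog}

\begin{theorem}[Bogomolov property]\label{thm:bog}
Let $V\subset\GG_a^d$ be an irreducible hypersurface over $\Kbar$ in
which the torsion points are not Zariski dense. Then there is an
$\e_0>0$ such that $\{y\in V(\Kbar):\hhat(y)<\e_0\}$ is not Zariski
dense in $V$.
\end{theorem}

We may assume that $d\ge2$ and that $V$ is defined by $P$. We make a
substitution $x_i\mapsto x_i+\f_{T^{k_i}}(x_d)$ for $i<d$, with rapidly
increasing $k_i$. It preserves torsion points, it changes $\hhat$ by a
bounded factor, and after scaling it makes $P$ monic in $x_d$. For
$x'\in\Kbar{}^{d-1}$ we put
\[
\Theta_w(x')=\sum_{P(x',\alpha)=0}G_w(\alpha),\qquad
\Theta(x')=\int\Theta_w(x').
\]

\begin{lemma}\label{lem:avg}
There are a non-zero $N_0\in A$ and a number $\theta_0>0$ such that for
every non-zero multiple $N$ of $N_0$, the average of $\Theta$ over
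$\f[N]^{d-1}$ is at least $\theta_0$.
\end{lemma}

\begin{proof}
The points of $V$ that lie over torsion points $x'$ are dense in $V$,
so they are not all torsion. Hence $\Theta(x'_0)>0$ for some
$x'_0\in\f[N_0]^{d-1}$. We enlarge $K$ so that $x'_0$ is rational. Then
there are a place $v$ and a number $\theta>0$ with
$\Theta_w(x'_0)=2\theta$ for all $w$ above $v$.

For $a\in A$, the polynomial
$\prod_{P(x',\alpha)=0}\bigl(Y-\f_a(\alpha)\bigr)$ has coefficients
$R_i\in K[x']$. Gauss's lemma shows that for $w$ above $v$,
\[
\log\max_i\bigl|R_i(x')\bigr|_w=|a|^r\Theta_w(x')+O(1),
\]
uniformly in $a$ and $x'$. Fix $a$ with $|a|$ large, and let $R$ be a
coefficient that attains the maximum at $x'_0$. Then
\[
\bigl|R(x')\bigr|_w\ge\bigl|R(x'_0)\bigr|_w
\quad\Longrightarrow\quad\Theta_w(x')\ge\theta .
\]

We now use a standard argument from low degree testing. Let
$k=\deg R$. For all $h_0,\dots,h_k\in\f[N]^{d-1}$,
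\[
\sum_{I\subset\{0,\dots,k\}}(-1)^{\#I}R\Bigl(x'_0+\sum_{i\in I}h_i\Bigr)=0 .
\]
So some term with $I\ne\emptyset$ is at least as large as $R(x'_0)$ at
$w$. If the $h_i$ are independent and uniformly distributed, then so is
each single argument $x'_0+\sum_Ih_i$ with $I\ne\emptyset$ uniformly
distributed on $\f[N]^{d-1}$. Hence $\Theta_w\ge\theta$ on a proportion
at least $2^{-k-1}$ of $\f[N]^{d-1}$, and we may take
$\theta_0=2^{-k-1}\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:bog}$]
We use the following facts about nef adelic line bundles on a
projective variety over $K$; see \cite{Zha}, and \cite{Gub} for
function fields.
\begin{parts}
\Part{(1)} Their intersection numbers on effective cycles are
non-negative.
\Part{(2)} Let $Z$ be an effective $k$-cycle, and let $s$ be a section
of $M_0$ that vanishes identically on no component of $Z$ and satisfies
$\|s\|_w\le e^{c(w)}$. Then
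\[
\overline M_0\cdots\overline M_k\cdot Z\ge
\overline M_1\cdots\overline M_k\cdot\operatorname{div}(s|_Z)
-\Bigl(\int c\Bigr)M_1\cdots M_k\cdot Z .
\]
\Part{(3)} (Zhang's inequality) If $L$ is ample and $Y$ is a variety of
dimension $k$, then the essential minimum of $h_{\overline L}$ on $Y$ is
at least $(\overline L{}^{k+1}\cdot Y)/\bigl((k+1)L^k\cdot Y\bigr)$.
\end{parts}

On $(\PP^1)^d$, let $\overline L_i$ be the pullback of $\Ocal(1)$ from
the $i$-th factor, with the canonical metric
$\|1\|_w=e^{-G_w(x_i)}$. It is nef, and its height is $\hhat(x_i)$. Let
$Z_0$ be the closure of $V$. By (1), and by (3) for
$\overline L=\sum\overline L_i$, it suffices to prove that
$\overline L_1\cdots\overline L_d\cdot Z_0>0$.

For $0\le i\le d-1$, let $Z_i$ be the closure of the affine cycle
\[
P=\f_N(x_1)=\dots=\f_N(x_i)=0,
\]
and put $I_i=|N|^{-ri}\,\overline L_{i+1}\cdots\overline L_d\cdot Z_i$.
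The section $\f_N(x_{i+1})$ of $|N|^rL_{i+1}$ has norm at most
$e^{c(w)}$, with $c$ independent of $N$. Let $i\le d-2$. Since $P$ is
monic in $x_d$, this section vanishes identically on no component of
$Z_i$, and it cuts out $Z_{i+1}$ plus an effective cycle at infinity.
Also
\[
L_{i+2}\cdots L_d\cdot Z_i\le|N|^{ri}\deg P.
\]
So (1) and (2) give $I_i\ge I_{i+1}-C|N|^{-r}$. Finally, $I_{d-1}$ is
the average of $\Theta$ over $\f[N]^{d-1}$. Letting $|N|\to\infty$ in
Lemma~\ref{lem:avg}, we obtain $I_0\ge\theta_0>0$.
\end{proof}

\section{Counting the points of a hypersurface on a line}\label{sec:count}

A sequence in $\Kbar{}^d$ is \emph{generic} if every hypersurface
contains only finitely many of its terms. We say that $P$ is
\emph{degenerate} if it is invariant under translation by
$\f_a(\GG_a)$ for some non-zero $a\in A^d$.

\begin{proposition}\label{prop:count}
Let $(\xi_j)$ be a generic sequence, and let $b_j\in A^d$ be non-zero
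vectors whose directions converge in $\PP^{d-1}(F_\infty)$. Put
$\ell_j(x)=\xi_j+\f_{b_j}(x)$.
\begin{parts}
\Part{(a)} If $P$ is not degenerate, then $\deg(P\circ\ell_j)/|b_j|^r$
does not tend to $0$.
\Part{(b)} If $W\subset\GG_a^d$ is closed and $\dim W\le d-2$, then
\[
\#\bigl\{\g\in\Kbar:\ell_j(\g)\in W\bigr\}=o\bigl(|b_j|^r\bigr).
\]
\end{parts}
\end{proposition}

We write $b_j=s_j\bigl(\beta+o(1)\bigr)$ with $s_j\in F_\infty$ and
$\beta\in F_\infty^d$, where $|\beta|=1$. The zero polynomial is given
degree $0$.

\begin{proof}[Proof of Proposition~$\ref{prop:count}$\textup{(a)}]
Suppose that the ratio tends to $0$. Choose a non-singular matrix $g$
over $A$ whose first $k$ columns span the smallest $F$-rational
subspace containing $\beta$. We replace $b_j$ by
$\operatorname{adj}(g)\,b_j$, and $\beta$ accordingly. Then
$\beta_1,\dots,\beta_k$ are linearly independent over $F$, the other
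$\beta_i$ vanish, and
\begin{equation}\label{eq:hyp}
\deg_xP\bigl(\xi_j+\f_g\circ\f_{b_j}(x)\bigr)=o\bigl(|b_j|^r\bigr).
\end{equation}

Fix a non-principal ultrafilter on the indices $j$, and let $\KK$ be
the corresponding ultrapower of $\Kbar$. It is algebraically closed. An
element $R\in\KK[x_1,\dots,x_d]$ is represented by polynomials $R_j$ of
bounded degree. Let $B$ be the $\KK$-algebra of those $R$ for which
$\deg(R_j\circ\f_{b_j})/|b_j|^r$ tends to $0$ along the ultrafilter. It
contains $x_{k+1},\dots,x_d$.

\begin{claim}\label{claim:add}
The algebra $B$ contains no non-zero additive polynomial
$f(x_1,\dots,x_k)$.
\end{claim}

Write $|T|^r=p^h$. The polynomials $\f_{T^m}(x)^{p^l}$ with $m\ge0$ and
$0\le l<h$ have distinct degrees, and they form a basis of the additive
polynomials in one variable. Sending $\f_{T^m}(x)^{p^l}$ to $T^m$ times
the $l$-th basis vector identifies these polynomials with $\KK[T]^h$.
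Under this identification, composing on the right with $\f_T$ is
multiplication by $T$.

As $A^k$ is finitely generated over $\FF_p[T]$, the map
$b\mapsto f\circ\f_b$ takes values in $E[T]^h$ for some finite
$\FF_p$-subspace $E\subset\KK$. A choice of basis of $E$ turns it into
an $\FF_p[T]$-linear map $\Psi\colon A^k\to\FF_p[T]^{h\dim E}$. This
basis is independent over $\FF_p$ in almost all components $j$. For
those $j$ we therefore have
\[
\deg(f_j\circ\f_b)\ge\bigl|\Psi(b)\bigr|^r\qquad\text{for all $b\in A^k$,}
\]
where polynomials in $T$ are measured by $|\cdot|$.

The kernel of $\Psi$ is an $A$-submodule of rank less than $k$, because
$f\ne0$. Extend $\Psi$ to $F_\infty^k=A^k\otimes\FF_p((1/T))$. Its kernel
becomes a proper $F$-rational $F_\infty$-subspace, so it does not
contain $(\beta_1,\dots,\beta_k)$. The size of $\Psi(b)$ is comparable
to the distance from $b$ to this kernel. Hence $\Psi$ has size
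$\gg|b_j|$ on the first $k$ coordinates of $b_j$. This proves
Claim~\ref{claim:add}.

\smallskip
Let $\Gcal\subset\KK^d$ be the Zariski closure of the group of all
points $\bigl(\f_{b_j}(y_j)\bigr)_j$ with $y_j\in\Kbar$. Translation by
such a point preserves $B$. The stabilizer of a subspace of the
polynomials of bounded degree is closed, so translation by $\Gcal$
preserves $B$. Moreover, every polynomial that vanishes on $\Gcal$ lies
in $B$.

The closed subgroup $\Gcal$ is defined by additive polynomials
\cite[\S20]{Hum}. These lie in $B$, so by Claim~\ref{claim:add} they do
not involve $x_1,\dots,x_k$. Thus $\Gcal$ contains $U=\KK^k\times0$.

\begin{claim}\label{claim:inv}
For every $R\in B$, the restriction of $R$ to $\Gcal$ is invariant under
translation by $U$.
\end{claim}

We use induction on the total degree of $R$. For $y\in\Gcal$, the
polynomial $R(x+y)-R(x)$ lies in $B$ and has smaller degree, so it
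takes the same value at $s\in U$ as at $0$. That is,
\[
R(y+s)=R(y)+f(s)\qquad\text{for $y\in\Gcal$ and $s\in U$,}
\]
where $f(s)=R(s)-R(0)$. Taking $y\in U$ shows that $f$ is an additive
polynomial in $x_1,\dots,x_k$. On $\Gcal$ we have
\[
f=R-R(0,\dots,0,x_{k+1},\dots,x_d),
\]
so $f\in B$. Claim~\ref{claim:add} gives $f=0$, which proves
Claim~\ref{claim:inv}.

\smallskip
By \eqref{eq:hyp}, the polynomials $P\bigl(\xi_j+\f_g(x)\bigr)$ define an
element of $B$. Let $a$ be the first column of $g$ and let $s\in\Kbar$.
Claim~\ref{claim:inv} gives $P\bigl(\xi_j+\f_a(s)\bigr)=P(\xi_j)$ for
infinitely many $j$. Since $(\xi_j)$ is generic, this forces
$P\bigl(x+\f_a(s)\bigr)=P(x)$. So $P$ is degenerate, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{prop:count}$\textup{(b)}]
We may assume that $d\ge2$. For large $M$, the norm
\[
\|a\|=\max\bigl\{|a|/M,\ M^{d-1}|a\cdot\beta|\bigr\}
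\]
on $F_\infty^d$ has a unit ball whose volume is bounded above and below
independently of $M$. By Minkowski's second theorem \cite{Mah}, there
are linearly independent vectors $a^{(1)},\dots,a^{(d)}\in A^d$ whose
norms $\nu_i$ satisfy $\prod\nu_i\le C$. The polynomials
\[
\pi_i(x)=\sum_l\f_{a^{(i)}_l}(x_l)
\]
are algebraically independent, and they satisfy
\[
\deg\pi_i\le(\nu_iM)^r,\qquad
\limsup_{j\to\infty}\frac{\deg(\pi_i\circ\ell_j)}{|b_j|^r}
=\bigl|a^{(i)}\cdot\beta\bigr|^r\le\bigl(\nu_iM^{1-d}\bigr)^r .
\]

For $D\ge1$, there are at least $D^d/C$ monomials $\prod\pi_i^{k_i}$
with $k_i\nu_i^r\le D$ for all $i$. They have degree at most $dDM^r$, so
their restrictions to $W$ span a space of dimension
$O_W\bigl((DM^r)^{d-2}\bigr)$. Take $D=C'M^{r(d-2)/2}$ with $C'$ large in
terms of $W$. Then some non-zero linear combination $R$ of these
monomials vanishes on $W$, and
\[
\limsup_{j\to\infty}\frac{\deg(R\circ\ell_j)}{|b_j|^r}\le dDM^{r(1-d)}=dC'M^{-rd/2}.
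\]
For large $j$ we have $R(\xi_j)\ne0$, so $R\circ\ell_j$ is a non-zero
polynomial that vanishes at every $\g$ being counted. Now let
$M\to\infty$.
\end{proof}

\section{Proof of Ih's conjecture for Drinfeld modules}\label{sec:proof}

\begin{proof}[Proof of Theorem~$\ref{thm:ih}$]
As explained in Section~\ref{sec:red}, we must show that the torsion
points are dense in the hypersurface $V$ defined by $P$. We use
induction on $d$.

After enlarging $K$ and $S$, we may factor $P$ into absolutely
irreducible polynomials with $S$-integral coefficients. Torsion points
are integral outside $S$. So if $P(\xi)$ is an $S$-unit, then so is the
value at $\xi$ of each factor. We may thus assume that $P$ is
absolutely irreducible.

\smallskip\noindent\textbf{Case 1: $P$ is degenerate.}\enspace
This cannot happen if $d=1$. Suppose that $P$ is invariant under
$\f_a(\GG_a)$, and choose a non-singular matrix $g$ over $A$ with first
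column $a$. Then $P\circ\f_g$ does not involve $x_1$, and as a polynomial
in $d-1$ variables it satisfies the hypothesis of the theorem. By
induction, the torsion points are dense in $\f_g^{-1}(V)$, and hence
they are dense in $V$.

\smallskip\noindent\textbf{Case 2: $P$ is not degenerate.}\enspace
Suppose that the torsion points are not dense in $V$. By
Theorem~\ref{thm:bog}, there are a number $\e_0>0$ and a closed subset
$W\subset V$ with $\dim W\le d-2$ such that $\hhat\ge\e_0$ on
$V\smallsetminus W$.

Since $\Kbar$ is countable, there is a generic sequence of torsion
points $\xi_j$ such that each $P(\xi_j)$ is an $S$-unit. Let $b_j$ be
given by Proposition~\ref{prop:line}, and put
$\ell_j(x)=\xi_j+\f_{b_j}(x)$ and $Q_j=P\circ\ell_j$. The orders of the
$\xi_j$ tend to infinity, so Theorem~\ref{thm:small} gives
\begin{equation}\label{eq:tozero}
\sum_{Q_j(\g)=0}\hhat(\g)\longrightarrow0 .
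\end{equation}

We pass to a subsequence along which the directions of the $b_j$
converge. By Proposition~\ref{prop:count}(a), we may pass to a further
subsequence with $\deg Q_j\ge2\e_1|b_j|^r$ for some $\e_1>0$. By
Proposition~\ref{prop:count}(b) and Lemma~\ref{lem:mult}, only
$o\bigl(|b_j|^r\bigr)$ roots of $Q_j$, counted with multiplicity, satisfy
$\ell_j(\g)\in W$. So for large $j$, at least $\e_1|b_j|^r$ roots satisfy
\[
\e_0\le\hhat\bigl(\ell_j(\g)\bigr)\le d\,|b_j|^r\,\hhat(\g).
\]
The sum in \eqref{eq:tozero} is then at least $\e_0\e_1/d$. This
contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIR}
M.~Baker, S.-I.~Ih and R.~Rumely, A finiteness property of torsion
points, \emph{Algebra Number Theory} \textbf{2} (2008), 217--248.

\bibitem{BM}
W.~D.~Brownawell and D.~W.~Masser, Vanishing sums in function fields,
\emph{Math. Proc. Cambridge Philos. Soc.} \textbf{100} (1986), 427--434.

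\bibitem{Che}
Q.~Cheng, Small sums of roots of unity: polylogarithmic exceptional
sets and conditional separation, arXiv:2610.27231 (2026).

\bibitem{dJLS}
R.~de~Jong, N.~Looper and F.~Shokrieh, Integral torsion points on
abelian varieties over function fields, arXiv:2601.19757 (2026).

\bibitem{Den}
L.~Denis, Hauteurs canoniques et modules de Drinfeld,
\emph{Math. Ann.} \textbf{294} (1992), 213--223.

\bibitem{DH}
V.~Dimitrov and P.~Habegger, Galois orbits of torsion points near
atoral sets, \emph{Algebra Number Theory} \textbf{18} (2024).

\bibitem{Ghi}
D.~Ghioca, Integral points for Drinfeld modules,
\emph{J. Number Theory} \textbf{140} (2014), 93--121.

\bibitem{GT}
D.~Ghioca and T.~J.~Tucker, Equidistribution and integral points for
Drinfeld modules, \emph{Trans. Amer. Math. Soc.} \textbf{360} (2008),
4863--4887.

\bibitem{Gos}
D.~Goss, \emph{Basic Structures of Function Field Arithmetic},
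Springer, 1996.

\bibitem{Gub}
W.~Gubler, Equidistribution over function fields,
\emph{Manuscripta Math.} \textbf{127} (2008), 485--510.

\bibitem{Hab}
P.~Habegger, Diophantine approximations on definable sets,
\emph{Selecta Math.} \textbf{24} (2018), 1633--1675.

\bibitem{Hum}
J.~E.~Humphreys, \emph{Linear Algebraic Groups}, Springer, 1975.

\bibitem{Mah}
K.~Mahler, An analogue to Minkowski's geometry of numbers in a field of
series, \emph{Ann. of Math.} \textbf{42} (1941), 488--522.

\bibitem{MS}
Y.~Matsuzawa and J.~H.~Silverman, The distribution relation and inverse
function theorem in arithmetic geometry, arXiv preprint (2020).

\bibitem{Mye}
G.~Myerson, How small can a sum of roots of unity be?,
\emph{Amer. Math. Monthly} \textbf{93} (1986), 457--459.

\bibitem{PR}
R.~Pink and E.~R\"utsche, Adelic openness for Drinfeld modules in
generic characteristic, \emph{J. Number Theory} \textbf{129} (2009),
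882--907.

\bibitem{Sca}
T.~Scanlon, Diophantine geometry of the torsion of a Drinfeld module,
\emph{J. Number Theory} \textbf{97} (2002), 10--25.

\bibitem{SV}
K.-O.~St\"ohr and J.~F.~Voloch, Weierstrass points and curves over
finite fields, \emph{Proc. London Math. Soc.} \textbf{52} (1986), 1--19.

\bibitem{Zha}
S.~Zhang, Small points and adelic metrics,
\emph{J. Algebraic Geom.} \textbf{4} (1995), 281--300.

\end{thebibliography}

\end{document}
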